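\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title[Generalized Manifolds That Are Not Codimension One Factors]{Resolvable Generalized Manifolds That Are Not Codimension One Manifold Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For every $n\geq 4$ we construct a compact resolvable generalized $n$-manifold $X$ such that $X\times\R$ does not have the disjoint disks property, and hence is not a manifold. Every $n$-manifold, $n\geq4$, has a cell-like decomposition whose decomposition space is a generalized manifold with the same defect. This answers a question of Halverson and Repov\v{s} and settles the cell-like form of the Generalized R.~L.~Moore Problem negatively in all dimensions $n\geq4$.
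\end{abstract}

\maketitle

\section{Introduction}

In this paper we show that crossing a resolvable generalized manifold with a line need not produce a manifold. A space $X$ for which $X\times\R$ is a manifold is called a \emph{codimension one manifold factor}. Daverman \cite{Dav} proved that $X\times\R^2$ is a manifold whenever $X$ is a resolvable generalized manifold of dimension $n\geq3$. The question whether one line already suffices is known as the Product with a Line Problem or, for decomposition spaces of $\R^n$, as the Generalized R.~L.~Moore Problem. It goes back to Bing's work on the dogbone space in the 1950s and was still reported as open in 2026 \cite{GV}. See \cite{HRsurvey} for its history.

Halverson and Repov\v{s} \cite{HR} gave three sufficient conditions, the ribbons properties, and asked whether every finite-dimensional resolvable generalized manifold of dimension $n\geq4$ is a codimension one manifold factor. We show that the answer is no in each of these dimensions. For every $n\geq4$ there is a cell-like map of $S^2\times S^{n-2}$ onto a generalized $n$-manifold $X$ such that $X\times\R$ fails to have the disjoint disks property (Theorem \ref{main}). The example can be transplanted into any $n$-manifold, in particular into $\R^n$ (Corollary \ref{any}). We do not settle the case $n=3$, and we do not claim that the decompositions are cellular.

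The space $X$ is an inverse limit of copies of $S^2\times S^{n-2}$. Each bonding map forces every singular $2$-sphere to grow ``tentacles'' along a prescribed family of paths. If two spheres in $X\times\R$ are disjoint, then wherever their projections to $X$ are very close, one sphere lies above the other. The tentacles extend this comparison to points that are less close. A priori the extension depends on the choice of a connecting path. It does not, because the relevant fundamental groups are generated by torsion and a linear order has no symmetry of finite order other than the identity. Passing to coarser and coarser scales, we find that one sphere lies above the other throughout, and this is false for a suitable pair of spheres.

\section{Manifold Factors and Characterizations}

A compact subset of a manifold is \emph{cell-like} if it contracts in each of its neighborhoods. A proper surjection is cell-like if its point inverses are. A \emph{generalized $n$-manifold} is a locally compact, finite-dimensional ANR homology $n$-manifold, and it is \emph{resolvable} if it is a cell-like image of a manifold. A space has the \emph{disjoint disks property} (DDP) if any two maps of a $2$-cell into it have arbitrarily close approximations with disjoint images. We use three standard results.
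\begin{itemize}
\item A finite-dimensional cell-like image of an $n$-manifold is a generalized $n$-manifold \cite{Davbook,Lacher}.
\item In a locally compact ANR with the DDP, any two maps of finite $2$-complexes can be approximated by maps with disjoint images \cite[Proposition 24.1]{Davbook}.
\item A resolvable generalized manifold of dimension at least $5$ is a manifold if and only if it has the DDP \cite{Edwards,Davbook,DH5}.
\end{itemize}

Earlier work on the problem has produced positive answers under additional hypotheses. For $n\geq4$, a resolvable generalized $n$-manifold is a codimension one manifold factor if it has any of the following:
\begin{itemize}
\item the disjoint arc-disk property \cite{Dav};
\item the disjoint homotopies property \cite{Hal};
\item the disjoint concordances property \cite{DH}, or equivalently the disjoint topographies property \cite{HR}, which is also necessary;
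\item the crinkled ribbons property, the fuzzy ribbons property, or the twisted crinkled ribbons property together with $1$-LCC embedded points \cite{HR};
\item the piecewise disjoint arc-disk property \cite{HRpiece}.
\end{itemize}

Several of our ingredients have precedents. Wild Cantor sets force singular disks to be large in the ghastly spaces of Daverman and Walsh \cite{DWghastly}, although those spaces are codimension one manifold factors. Acyclic complexes are used to build decompositions in \cite{DWacyclic}. Without its torsion conclusion, the extension in Lemma \ref{cantor} is an instance of Dranishnikov's generalized Eilenberg--Borsuk theorem \cite{Dra}. Linear orders on fibers, and torsion, appear as obstructions to lifting maps to embeddings in \cite{Gor,Mel}. In the opposite direction, Edwards and Miller \cite{EM} shrink decompositions by using Rubin's observation that the universal cover of a wedge of circles injects into the product of the wedge with $\R$.

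Throughout, $n\geq4$, $I=[0,1]$, and
$$M=S^2\times S^{n-2}$$
is the Riemannian product of unit spheres. Open balls are written $B(x,r)$; those of radius at most $1$ are convex. The reverse of a path $w$ is $\bar w$. A compact subset of $M$ of dimension at most $1$ is nowhere dense, and paths can be pushed off it by small homotopies. If a closed subset of $S^2$ separates two points, then so does one of its components.

\section{Torsion Arcs}

We begin by constructing wild arcs that detect linking and whose complements have many elements of finite order.

\begin{defn}
A loop is \emph{torsional in} a space $V$ if its class in the fundamental group of $V$ is a product of elements of finite order. A subset of $V$ is \emph{torsional in $V$} if it lies in one path component of $V$ and all its loops are torsional in $V$. A compact set $Y\subset M$ of dimension at most $1$ is a \emph{torsion set} if, for every open $V\subset M$, each loop in $V-Y$ that is null-homotopic in $V$ is torsional in $V-Y$. A \emph{torsion arc} is an arc that contains a totally disconnected torsion set and is locally piecewise smooth off that set.
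\end{defn}

The torsional classes form a normal subgroup. By subdividing null-homotopies, it suffices to check the defining property of a torsion set for small $V$. Hence a finite disjoint union of torsion sets is a torsion set. Since $n\geq4$, singular disks can be moved off smooth arcs, so every torsion arc is a torsion set.

Let $P=\langle z,z'\mid (zz')^2=z^3,\ (zz')^2=z'^5\rangle$ be the binary icosahedral group, and let $Z$ be the $2$-complex of this presentation. Then $Z$ is acyclic, $z$ has order $6$, and $P$ is the normal closure of $z$.

\begin{lem}\label{cantor}
Let $C\subset M$ be a compact connected smooth $n$-manifold with nonempty boundary, let $F\subset M$ be compact with $\dim F\leq1$, and let $\varphi:\partial C\to Z$ be a map. Then $\varphi$ extends over $C-Y$ for some totally disconnected torsion set $Y\subset\Int C-F$. Moreover, any two points of $\partial C-F$ are the ends of an arc in $C-F$ that contains $Y$, is locally piecewise smooth off $Y$, and has its interior in $\Int C$.
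\end{lem}

\begin{proof}
Since $Z$ is a connected ANR, $\varphi$ extends over $F\cap C$, and then over a neighborhood of $\partial C\cup(F\cap C)$. This gives a map $\varphi_0:C-Y_0\to Z$, where $Y_0$ is a compact subset of $U_0=\Int C-F$.

Suppose we have a map $\varphi_i:C-Y_i\to Z$, where $Y_i$ is a compact subset of an open set $U_i$. Choose a compact PL $n$-manifold $L\subset U_i$ with $Y_i\subset\Int L$. Take the barycentric subdivision of a fine triangulation of $L$, and color each vertex with the dimension of the simplex of which it is the barycenter. Attach $n+1$ cones to $Z$, one for each color. As $Z$ is acyclic, the union of any nonempty set of these cones is contractible. We can therefore extend $\varphi_i|_{\partial L}$ over $L$, skeleton by skeleton, sending each simplex into the cones that have the colors of its vertices. Open stars of distinct vertices of the same color are disjoint. Hence each connected set that is mapped into the complement of $Z$ lies in one open star, and we may assume it has diameter less than $2^{-i}$.

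Let $Z'$ be $Z$ with a $2$-cell attached along $z$. It is simply connected, so the inclusion of the acyclic $2$-complex $Z$ into $Z'$ is null-homotopic and extends over the cones. Composing, we get a map $C\to Z'$ that agrees with $\varphi_i$ off $\Int L$. Make it transverse to a point of the new cell. The preimage of a small disk about that point is a tubular neighborhood $T_{i+1}=A\times B^2\subset U_i$ of a closed codimension two submanifold $A$. The components of $T_{i+1}$ have diameter less than $2^{-i}$. Retracting the rest of the cell gives a map $C-\Int T_{i+1}\to Z$ that sends each meridian $\{a\}\times\partial B^2$ to $z$.

In each component of $T_{i+1}$ choose a chart $\R^{n-2}\times B^2$. Since $n\geq4$, it contains
$$Q=\{((1-|\zeta|)\zeta,\ \zeta^6):\zeta\in\mathbb C,\ |\zeta|\leq1\}\subset\mathbb C\times B^2.$$
The set $Q$ is a $2$-cell attached to a meridian by a map of degree $6$, and it is otherwise disjoint from $\partial T_{i+1}$. As $z^6=1$, our map extends over all the sets $Q$, and then over an open neighborhood of their union with $C-\Int T_{i+1}$. Call the extension $\varphi_{i+1}$ and the complement of its domain $Y_{i+1}$. Let $U_{i+1}$ be $\Int T_{i+1}$ with the sets $Q$ removed.

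Put $Y=\bigcap T_i$. The maps $\varphi_i$ stabilize on $C-Y$ to an extension of $\varphi$. Suppose a loop in $V-Y$ bounds a singular disk in an open set $V$. For large $i$ the loop misses $T_i$, and every component of $T_i$ that meets the disk lies in $V$. By transversality the loop is, in $V-Y$, a product of conjugates of meridians of those components. These meridians have finite order in $V-Y$, because the sets $Q$ miss $Y$. Thus $Y$ is a torsion set.

Finally, $T_{i+1}$ separates no component of $T_i$. We can therefore choose piecewise smooth arcs in $C-F$ with the given ends, the $i$th of which meets each component of $T_i$ in a single subarc, parametrized by an interval of length less than $2^{-i}$. Each arc is obtained from the preceding one by rerouting these subarcs within their components. The limit is the required arc.
\end{proof}

\begin{lem}\label{detect}
Let $B\subset M$ be an open ball of radius less than $1$. Let $N\subset B$ be a closed connected smooth codimension two submanifold with trivial normal bundle, and let $C\subset B$ be a closed tubular neighborhood of $N$. Let $F\subset M$ be compact with $\dim F\leq1$. Then there are
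\begin{enumerate}
\item a torsion arc $\Gamma_0\subset C-F$ that ends on $\partial C$ and otherwise misses $\partial C$;
\item an open set $R$ containing $(M-\Int C)\cup\Gamma_0$; and
\item a map $\varphi:M-\Gamma_0\to Z\vee Z$ that is constant outside $B$,
\end{enumerate}
with the following property. If a loop $\gamma$ in $R-\Gamma_0$ is freely homotopic in $R$ to a loop in $B-C$ having nonzero linking number with $N$, then $\varphi\gamma$ is not null-homotopic.
\end{lem}

\begin{proof}
Write $Z\vee Z=Z_1\vee Z_2$, with fundamental group $P_1*P_2$, and let $z_i\in P_i$ be the copy of $z$. Put $\mu=z_1z_2$. We first observe that the subgroups
$$\langle\mu\rangle,\qquad z_1^{-1}P_2z_1,\qquad z_2P_1z_2^{-1}$$
generate their free product $H$. Indeed, write out a reduced word in these three subgroups as a word in $P_1*P_2$. Each letter has at least two syllables. Where two letters meet, the adjacent syllables either lie in different factors or multiply to $z_1^{\pm2}$ or $z_2^{\pm2}$, neither of which is $1$. So no cancellation occurs. In particular, there is a homomorphism $h:H\to\mathbb Z$ with $h(\mu)=1$.

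The linking number with $N$ is represented by a map $M-\Int C\to\partial B^2$ that is constant outside $B$. For a suitable trivialization $C=N\times B^2$ we may assume that this map is the projection on $\partial C$. Extend it by the projection to a map $\psi:M\to B^2$. Choose disjoint disks $B_1,B_2\subset\Int B^2$, and put $C_i=N\times B_i$ and $\Pi=B^2-\Int(B_1\cup B_2)$. Map $\Pi$ to a wedge of two circles by a homotopy equivalence, and map the circles to $z_1$ and $z_2$, so that $\partial B_i$ goes to $z_i$ and $\partial B^2$ goes to $\mu$. Composing with $\psi$ defines $\varphi$ off $\Int(C_1\cup C_2)$. By Lemma \ref{cantor}, $\varphi$ extends over $C_i-Y_i$ with values in $Z_i$. Put $Y=Y_1\cup Y_2$.

Paths in $N\times\Pi$ realize every word in $z_1,z_2$. So there are disjoint, properly embedded smooth arcs $\beta_1,\beta_2$ in $N\times\Pi$, missing $F$, whose ends are sent to the base point and such that
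\begin{itemize}
\item $\beta_2$ runs from $\partial C$ to $\partial C_2$, and $\varphi\beta_2$ represents $z_1^{-1}$;
\item $\beta_1$ runs from $\partial C_2$ to $\partial C_1$, and $\varphi\beta_1$ represents $z_1z_2$.
\end{itemize}
Using Lemma \ref{cantor}, let $\Gamma_0$ run through $Y_1$ in $C_1$, then along $\bar\beta_1$, then through $Y_2$ in $C_2$, and finally along $\bar\beta_2$. Let $R$ be an open regular neighborhood of
$$(M-\Int C)\cup\beta_2\cup C_2\cup\beta_1\cup C_1.$$

Take the initial point of $\beta_2$ as base point. By van Kampen's theorem, $\pi_1(R-Y)$ is generated by the fundamental groups of $M-\Int C$, $C_2-Y_2$ and $C_1-Y_1$. The map $\varphi$ sends these into $\langle\mu\rangle$, into $z_1^{-1}P_2z_1$, and into a conjugate of $z_2P_1z_2^{-1}$ by an element of $z_1^{-1}P_2z_1$, respectively. Hence $h\varphi_*:\pi_1(R-Y)\to\mathbb Z$ is defined. Since $Y$ is a torsion set, it factors through $\pi_1(R)$. On loops in $B-C$ it is the linking number with $N$. Thus it does not vanish on $\gamma$.
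\end{proof}

\section{Sliding Maps}

The bonding maps of our inverse sequence will slide torsion arcs along themselves. In this section we control the fundamental groups of their preimages.

\begin{defn}
Let $M'$ be $M$ or $S^2$. A map $q:M\to M'$ is \emph{$\delta$-good} if $q^{-1}B(y,r)$ is torsional in $q^{-1}B(y,r+\delta)$ for all $y\in M'$ and $0<r\leq\frac12$.
\end{defn}

Let $\Gamma_1,\dots,\Gamma_J:I\to M$ be disjoint torsion arcs with disjoint open neighborhoods $O_1,\dots,O_J$. Fix a map $\rho:M\to I$ with $\rho\Gamma_j(u)=u$. Call a homotopy \emph{confined} if it is stationary off $\bigcup O_j$ and keeps each $O_j$ within itself.

Move the points $x$ near $\Gamma_j$ along short geodesics to $\Gamma_j\rho(x)$, and taper off. This is a confined homotopy from the identity to a map $c:M\to M$, which can be taken arbitrarily close to the identity. There is a compact neighborhood $W_0\subset\bigcup O_j$ of the arcs such that $c=\Gamma_j\rho$ on $W_0\cap O_j$. Given a map $t:M\to I$ that is $1$ on the arcs and $0$ off $W_0$, define the \emph{slide}
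\begin{equation}\label{slide}
p(x)=\begin{cases}\Gamma_j(\max\{\rho(x),t(x)\})&\text{if }x\in W_0\cap O_j,\\ c(x)&\text{if }x\notin W_0.\end{cases}
\end{equation}
Scaling $t$ down to zero shows that $p$ is joined to the identity by a confined homotopy.

\begin{prop}\label{good}
For every $\delta>0$ there is a $\delta$-good slide, with $c$ as close to the identity as desired.
\end{prop}

\begin{proof}
Let $\Gamma$ be the union of the arcs, and give $K=(M\times\{0\})\cup(\Gamma\times I)$ the maximum metric. Then $p=\kappa\Phi$, where $\Phi=(c,t):M\to K$ and
$$\kappa(x,0)=x,\qquad\kappa(\Gamma_j(u),v)=\Gamma_j(\max\{u,v\}).$$
The space $K$ deformation retracts to $M\times\{0\}$ within the fibers of $\kappa$: first increase $u$ to $\max\{u,v\}$, then decrease $v$ to $0$. Hence $\kappa^{-1}B(y,r)$ is contractible for $r\leq\frac12$.

Call $(r,r')$ \emph{suitable} if $10r<r'<1$ and, for every $y\in M$, the set $\Gamma\cap B(y,5r)$ is empty or is contained in a subarc of $\Gamma$ lying in $B(y,r'/2)$. For any $r'<1$, all sufficiently small $r$ have this property. Choose $r_3$ so that $\kappa$ takes $r_3$-close points to $\delta$-close points. Then choose suitable pairs $(r_2,r_3)$ and $(r_0,r_1)$ with $r_0+r_1<r_2$. Take $c$ within $r_0/4$ of the identity, take $W_0$ so thin that it contains no ball of radius $r_0/4$, and fix an integer $m>1/r_0$.

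We will choose compact neighborhoods $W_1,\dots,W_m$ of $\Gamma$ with $W_{i}\subset\Int W_{i-1}$. Put $W_i=M$ for $i<0$ and $W_i=\emptyset$ for $i>m$. For each of our two pairs $(r,r')$, each $y$ in a fixed finite $r$-net of $M$, and integers $i<j$ with $i<m$ and $j>0$, consider
$$L=(\bar B(y,3r)\cap W_i)-\Int W_j,\qquad V=B(y,r'/2)\cap\Int W_{i-1}.$$
We claim that the $W_i$ can be chosen successively so that $L$ is always torsional in $V-W_{j+1}$. Only finitely many distinct conditions are involved.

For $i\geq1$, take $W_i$ so small that the geodesic from each $x\in W_i$ to $c(x)$ lies in $\Int W_{i-1}$. Then $L$ deforms within $V$ into a subarc of $\Gamma$, so it is null-homotopic in $V$. The same holds for $i\leq0$, when $V$ is a ball. If $j\geq m$, this proves the claim. If $j<m$, then $L$ lies in a compact polyhedron $L'\subset V-\Gamma$ that is null-homotopic in $V$. Since $\Gamma$ is a torsion set, $L'$ is torsional in $V-\Gamma$. This fact is witnessed by finitely many paths and homotopies, because $L'$ has finitely many components, each with finitely generated fundamental group. Choose $W_{j+1}$ to miss these and $L'$. The claim follows.

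Choose $t$ so that $t\geq i/m$ on $W_i$ and $t\leq i/m$ off $W_i$, for $0\leq i\leq m$. Given $k=(y',v)\in K$, take a net point $y$ within $r$ of $y'$. Let $i$ be the largest integer with $i/m\leq v-r$, and let $j$ be the smallest with $j/m\geq v+r$. Then $\Phi^{-1}B(k,r)\subset L$ and $V-W_{j+1}\subset\Phi^{-1}B(k,r')$. Thus, for both pairs,
\begin{equation}\label{local}
\Phi^{-1}B(k,r)\ \text{ is torsional in }\ \Phi^{-1}B(k,r').
\end{equation}
Moreover, every point of $K$ is within $r_0/2$ of $\Phi(M)$. This holds because $t$ takes the value $0$ on every ball of radius $r_0/4$, and takes all values on such a ball if it is centered on $\Gamma$.

We finish with the usual lifting argument (cf.\ \cite{Lacher}). Let $\gamma$ be a loop in $p^{-1}B(y,r)$, where now $r\leq\frac12$ is arbitrary. Extend $\Phi\gamma$ to a map $H$ of a disk into $\kappa^{-1}B(y,r)$. Triangulate the disk so that simplices have images of diameter less than $r_0/2$. For each vertex $v$ choose $x_v\in\Phi^{-1}B(H(v),r_0/2)$, using $\gamma$ on the boundary. For each interior edge $vv'$, join $x_v$ to $x_{v'}$ in $\Phi^{-1}B(H(v),r_1)$, using \eqref{local}. The boundary of a triangle with vertex $v$ now gives a loop in $\Phi^{-1}B(H(v),r_2)$. By \eqref{local} this loop is torsional in $\Phi^{-1}B(H(v),r_3)\subset p^{-1}B(y,r+\delta)$. Hence so is $\gamma$ in $p^{-1}B(y,r+\delta)$. The same construction, with an interval in place of the disk, joins any two points of $p^{-1}B(y,r)$ in $p^{-1}B(y,r+\delta)$.
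\end{proof}

\section{Cores and Tentacles}

In this section $0<\eta<10^{-3}$. A map $S^2\to M$ is \emph{essential} if its composite with the projection onto the first factor $S^2$ has nonzero degree.

\begin{defn}
Let $g:S^2\to M$ be a map. A point $a\in S^2$ is an \emph{$\eta$-core point} of $g$ if there is a point $a^*$ with $d(g(a),g(a^*))>10\eta$ that is not separated from $a$ by any continuum $\Lambda\subset S^2$ satisfying
$$\diam g(\Lambda)<\eta\quad\text{and}\quad g(\Lambda)\cap\big(B(g(a),3\eta)\cup B(g(a^*),3\eta)\big)=\emptyset.$$
\end{defn}

\begin{defn}
Let $g$ map $S^2$ to a metric space, and let $w$ be a path in that space. A path $\lambda:I\to S^2$ \emph{$e$-traces $w$ under $g$} if there is a map $\tau:I\to I$ fixing $0$ and $1$ such that $d(g\lambda(u),w\tau(u))<e$ for all $u\in I$.
\end{defn}

Tracing is compatible with reversal and concatenation, and it is unaffected by reparametrizing $w$. Our first lemma replaces an essential sphere by one that is made of core points.

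\begin{lem}[Core Lemma]\label{core}
For each essential map $g:S^2\to M$ there are an essential map $g':S^2\to M$, a triangulation of the domain of $g'$, and an $\eta$-core point $a_v$ of $g$ for each vertex $v$, such that:
\begin{enumerate}
\item $d(g'(y),g(a_v))<2\eta$ whenever $y$ and $v$ lie in a common simplex; and
\item if $v$ and $v'$ are adjacent, then $a_v$ and $a_{v'}$ are joined by a path whose image under $g$ has diameter less than $2\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal R$ be the simplicial complex whose vertices are the continua $\Lambda\subset S^2$ with $\diam g(\Lambda)<\eta$, and whose simplices are the finite sets of pairwise intersecting ones. Choose a point $a_\Lambda$ in each $\Lambda$. Order the vertices, and extend $\Lambda\mapsto g(a_\Lambda)$ to a map $G:\mathcal R\to M$ by iterated geodesic coning. The image of a simplex then lies in every ball of radius at most $1$ that contains the images of its vertices.

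Consider the simplicial maps $\xi$ from triangulated $2$-spheres to $\mathcal R$ for which $G\xi$ is essential. One exists: take a fine triangulation and send each vertex to its closed star, so that $G\xi$ is close to $g$. Choose $\xi$ with the fewest vertices in its image, and put $g'=G\xi$ and $a_v=a_{\xi(v)}$. Conditions (1) and (2) hold. It remains to show that $a=a_{\Lambda_0}$ is a core point for each vertex $\Lambda_0$ of the image.

Since $g'$ does not map into a small ball, the image has a vertex $\Lambda_1$ such that $a^*=a_{\Lambda_1}$ satisfies $d(g(a),g(a^*))>10\eta$. Suppose that a continuum $\Lambda$ as in the definition separates $a$ from $a^*$. Note that $\Lambda$ is a vertex of $\mathcal R$. Say that a vertex disjoint from $\Lambda$ has type $0$ if it lies in the component of $S^2-\Lambda$ containing $a$, and type $1$ otherwise. No edge joins the two types. The map $r_i$ that sends all vertices of type $i$ to $\Lambda$ and fixes the others is simplicial. On oriented chains,
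$$\mathrm{id}+r_0r_1=r_0+r_1,$$
because each simplex misses one of the types. The image of $r_0r_1$ lies in the star of $\Lambda$, which is a cone. Hence $Gr_i\xi$ is essential for $i=0$ or $i=1$.

Now $\Lambda_i$ and all its neighbors have type $i$, since their images under $g$ lie within $2\eta$ of $g(a_{\Lambda_i})$. At least one of these neighbors is in the image of $\xi$. So $r_i$ removes at least two vertices from that image and adds at most one. This contradicts minimality.
\end{proof}

The next proof is a variant of the classical argument for Janiszewski's theorem.

\begin{lem}[Linking Lemma]\label{link}
For each $x\in M$ there is a finite family of pairs $(N,C)$, where $N$ is a closed connected smooth codimension two submanifold with trivial normal bundle and $C\subset B(x,6\eta)$ is a closed tubular neighborhood of $N$, with the following property. Let $a$ be an $\eta$-core point of a map $g$ with $g(a)\in B(x,\eta)$, and let $V$ be the component of $g^{-1}B(x,7\eta)$ containing $a$. Then for some pair $(N,C)$ there is a loop $\gamma$ in $V$ such that $g\gamma$ misses $C$ and has nonzero linking number with $N$.
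\end{lem}

\begin{proof}
Write $\partial B(x,5\eta)$ as a union of closed sets $A_1,\dots,A_m$ of diameter less than $\eta/2$. Let $A_j^+$ be the closed $\eta/5$-neighborhood of $A_j$. Let $E_j$ be the closed neighborhood of $A_1\cup\dots\cup A_j$ of radius $(m-j)\eta/(5m)$, and let $E_0=\emptyset$. Then $E_j\subset\Int E_{j-1}\cup\Int A_j^+$. Choose smooth maps $\psi_j=(u_j,v_j):M\to I^2$ such that $u_j=1$ off $E_{j-1}$, $v_j=1$ off $A_j^+$, and $u_jv_j=0$ near $E_j$. Choose a small disk $\Delta_j\subset\Int I^2$ of regular values of $\psi_j$. Our pairs are the components $C$ of the sets $\psi_j^{-1}(\Delta_j)$, together with the preimages $N\subset C$ of the center of $\Delta_j$.

Let $g$, $a$, $V$ be given, and let $a^*$ be as in the definition of a core point. For compact $E\subset B(x,7\eta)$, write $E^g$ for the compact set $V\cap g^{-1}(E)$. Since $E_m=\partial B(x,5\eta)$, the set $E_m^g$ separates $a$ from $a^*$. Let $j$ be least such that $E_j^g$ does so. Then some path $\beta$ from $a$ to $a^*$ misses $E_{j-1}^g$. By the definition of a core point, no component of $(A_j^+)^g$ separates $a$ from $a^*$. So some path $\beta'$ from $a$ to $a^*$ misses $(A_j^+)^g$.

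Define a continuous map $\psi=(u,v):S^2\to I^2$ to be $\psi_jg$ on $V$ and $(1,1)$ elsewhere. Then $u=1$ on $\beta$ and $v=1$ on $\beta'$. Some component of $E_j^g$ separates $a$ from $a^*$, and so meets both paths. Near that component there is a path $\zeta$ from $\beta$ to $\beta'$ on which $uv=0$. Follow $\beta$ from $a$ to $\zeta$, then follow $\zeta$, and return to $a$ along $\beta'$. Under $\psi$, this loop goes once around $\partial I^2$.

Let $A=\psi^{-1}(\Delta_j)$, a compact subset of $V$. By the Mayer--Vietoris sequence, $H_1(V-A)\to H_1(S^2-A)$ is onto. Hence there is a loop $\gamma$ in $V-A$ such that $\psi_jg\gamma$ has nonzero winding number about $\Delta_j$. This winding number is the sum of the linking numbers of $g\gamma$ with the submanifolds $N$ arising from $\psi_j$, suitably oriented. One of them is therefore nonzero.
\end{proof}

\begin{thm}[Tentacle Theorem]\label{tentacle}
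Let $\Omega$ be a set of paths in $M$ that is compact in the uniform metric, and let $\delta>0$. There is a $\delta$-good map $p:M\to M$ such that:
\begin{enumerate}
\item $p$ is joined to the identity by a homotopy each of whose nonconstant tracks lies in the $11\eta$-neighborhood of some path in $\Omega$; and
\item if $f:S^2\to M$ is any map, $a$ is an $\eta$-core point of $pf$, and $w\in\Omega$ starts at $pf(a)$, then some path starting at $a$ $13\eta$-traces $w$ under $pf$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\Omega_0$ be a finite $\eta$-net in $\Omega$. We construct one arc for each $w\in\Omega_0$ and each pair $(N,C)$ that Lemma \ref{link} provides for the point $x=w(0)$. The arcs are constructed one after another, and $F$ denotes the union of those already built.

Apply Lemma \ref{detect} with $B=B(x,7\eta)$ to get $\Gamma_0$, $R$ and $\varphi$. Continue $\Gamma_0$ by a piecewise smooth arc in $M-(C\cup F)$ to a torsion arc $\Gamma:I\to M$ with
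\begin{gather*}
\Gamma[0,\tfrac12]\subset B(x,10\eta),\qquad\Gamma[\tfrac12,1]\cap\bar B(x,8\eta)=\emptyset,\\
d\big(\Gamma(\tfrac{1+u}2),w(u)\big)<10\eta\quad\text{for all }u\in I.
\end{gather*}
To obtain the second half of $\Gamma$, move $w$ off $x$, push it radially out of $B(x,9\eta)$, and put it in general position.

Having built all the arcs, fix $\rho$. Give the arcs disjoint neighborhoods, the neighborhood $O$ of $\Gamma$ being so small that it lies in $R$, lies within $\eta$ of $\Gamma$, and satisfies
$$O\cap B(x,8\eta)\subset\{y\in O:\rho(y)<\tfrac12\}\subset B(x,11\eta).$$
By Proposition \ref{good} there is a $\delta$-good slide $p$ with $d(c,\mathrm{id})<\eta$. It satisfies (1).

For (2), it suffices to $12\eta$-trace each $w\in\Omega_0$ whose initial point $x$ is within $\eta$ of $pf(a)$. Apply Lemma \ref{link} to $pf$ to get $V$, $\gamma$ and $(N,C)$. Let $\Gamma$, $O$, $R$, $\varphi$ be the objects belonging to $w$ and $(N,C)$. We can write $p=p_\Gamma p'$, where $p_\Gamma$ equals $p$ on $O$ and is the identity elsewhere. Replacing $f$ by $p'f$, we may assume that $p$ is a slide along the single arc $\Gamma$.

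Consider the open set
$$D=B(x,8\eta)\cup\{y\in O:\rho(y)<\tfrac12\}.$$
By \eqref{slide}, if $p(y)\in B(x,7\eta)$, then $y\in D$ and $t(y)<\frac12$. In particular, $f(V)\subset D-\Gamma$. The confined homotopy carries $f\gamma$ to $pf\gamma$ within $R$. By Lemma \ref{detect}, $\varphi f\gamma$ is not null-homotopic.

Let $V'$ be the component of $f^{-1}(D)$ containing $V$. Suppose that $f(V')$ misses $\Gamma$. Then $\varphi f$ is defined on $V'$ and is constant off the compact set $V'\cap f^{-1}\bar B(x,7\eta)$. It extends by this constant over $S^2$, so $\varphi f\gamma$ is null-homotopic, a contradiction. Hence there is a path $\lambda$ in $V'$ from $a$ to a point of $f^{-1}(\Gamma)$.

Put $\tau(u)=\max\{0,\,2tf\lambda(u)-1\}$, so that $\tau(0)=0$ and $\tau(1)=1$. Let $y\in D$. If $t(y)\leq\frac12$, then $p(y)\in B(x,12\eta)$. If $t(y)>\frac12$, then $\rho(y)<\frac12$, so $p(y)=\Gamma(t(y))$ is within $10\eta$ of $w(2t(y)-1)$. Thus $\lambda$ $12\eta$-traces $w$ under $pf$.
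\end{proof}

\section{Orders and the Descent Theorem}

We now formalize the information of which sphere lies above the other.

\begin{defn}
Let $g_1,g_2$ map $S^2$ into a metric space. An \emph{$\varepsilon$-order} on $(g_1,g_2)$ is a locally constant function
$$s:\{(a,b)\in S^2\times S^2:d(g_1(a),g_2(b))<\varepsilon\}\to\{+,-\}$$
for which there are no points $a,a',b,b'$ with
$$s(a,b)=s(a',b')=+\quad\text{and}\quad s(a',b)=s(a,b')=-.$$
\end{defn}

The definition is symmetric in the two signs. The basic example is the sign of $\tau_1(a)-\tau_2(b)$, for continuous real functions $\tau_i$ such that this difference does not vanish on the indicated set.

\begin{lem}\label{track}
Let $s$ be an $\varepsilon$-order on $(g_1,g_2)$. If $\lambda_i$ $\frac\varepsilon2$-traces the same path $w$ under $g_i$ for $i=1,2$, then $s(\lambda_1(0),\lambda_2(0))=s(\lambda_1(1),\lambda_2(1))$.
\end{lem}

\begin{proof}
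We may take the two parameter maps $\tau_i$ to be piecewise linear, nowhere locally constant, and equal to $0$ or $1$ only at the ends. By the mountain climbing theorem \cite{Whi}, there are maps $u_i:I\to I$ fixing $0$ and $1$ with $\tau_1u_1=\tau_2u_2$. Then $(\lambda_1u_1,\lambda_2u_2)$ is a path in the domain of $s$.
\end{proof}

\begin{thm}[Descent Theorem]\label{descent}
Let $q:M\to M'$ be $\varepsilon$-good, where $\varepsilon\leq\frac1{100}$. There is a compact set $\Omega$ of paths in $M$, each with $q$-image of diameter at most $20\varepsilon$, such that the following holds for all sufficiently small $\eta$.

Let $g_1,g_2:S^2\to M$ be essential, and let $s$ be a $100\eta$-order on $(g_1,g_2)$. Suppose that, for $i=1,2$, each $\eta$-core point $a$ of $g_i$ and each $w\in\Omega$ starting at $g_i(a)$, some path starting at $a$ $13\eta$-traces $w$ under $g_i$. Then there are essential maps $g_1',g_2':S^2\to M$ and an $\varepsilon$-order $s'$ on $(qg_1',qg_2')$. Moreover, each value $s'(y,y')$ equals $s(a,b)$ for some pair $(a,b)$ with $d(g_1(a),g_1'(y))<2\eta$.
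\end{thm}

\begin{proof}
\textbf{Step 1: the choice of $\Omega$.} By goodness and compactness there is $\ell_0\geq1$ such that any $x,x'\in M$ with $d(q(x),q(x'))\leq2\varepsilon$ are joined in $q^{-1}B(q(x),4\varepsilon)$ by a path of length at most $\ell_0$. Call such a path \emph{short}. Call a path $w$ \emph{moderate} if it has length at most $3\ell_0$ and $qw$ lies in $\bar B(qw(0),8\varepsilon)$.

Consider the loops $u$ of length at most $6\ell_0$ for which $qu$ lies in $\bar B(qu(0),8\varepsilon)$. By goodness, each is homotopic in $q^{-1}B(qu(0),10\varepsilon)$ to a product $u_1\cdots u_k$ such that, for some $m\geq1$, every $u_i^m$ is null-homotopic there. We may take these loops and based homotopies to be Lipschitz. After conjugation by a small geodesic, the same data serve for all nearby loops $u$. By the Arzel\`a--Ascoli theorem there is therefore a single number $L$ bounding $k$, $m$, the lengths of the $u_i$, and the lengths of all loops occurring in the homotopies.

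Put $\ell=10(L^2+\ell_0)$. Call a path \emph{admissible} if it has length at most $\ell$ and its $q$-image has diameter at most $20\varepsilon$. Let $\Omega$ be the compact set of admissible $\ell$-Lipschitz paths. Every admissible path is a reparametrization of one in $\Omega$. Take $\eta$ so small that $q$ sends $2\eta$-close points to $\frac\varepsilon2$-close points.

\medskip
\textbf{Step 2: comparison along a path.} Let $a$ and $b$ be core points of $g_1$ and $g_2$, and let $w$ be an admissible path from $g_1(a)$ to $g_2(b)$. Let $\lambda_1$ start at $a$ and $50\eta$-trace $w$, and let $\lambda_2$ start at $b$ and $50\eta$-trace $\bar w$. Such paths exist by hypothesis. Lemma \ref{track}, applied to $\lambda_1$ and $\bar\lambda_2$, allows us to define
$$\sigma(a,b,w)=s(\lambda_1(1),b)=s(a,\lambda_2(1)).$$
The two expressions show that $\sigma$ depends on neither $\lambda_1$ nor $\lambda_2$. It has the following properties.
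\begin{enumerate}
\item[(a)] It is unchanged by a homotopy of $w$, relative to the ends, through admissible paths.
\item[(b)] Suppose a core point $a'$ is joined to $a$ by a path whose $g_1$-image has diameter less than $2\eta$. Let $w'$ be the geodesic from $g_1(a')$ to $g_1(a)$, followed by $w$. If $w'$ is admissible, then $\sigma(a',b,w')=\sigma(a,b,w)$. The same holds for a change of $b$.
\item[(c)] If $\sigma(a,b,w_1)=+$, $\sigma(a',b,w_2)=-$, $\sigma(a',b',w_3)=+$, and $w_1\bar w_2w_3$ is admissible, then $\sigma(a,b',w_1\bar w_2w_3)=+$. The same holds with the signs interchanged.
\end{enumerate}
For (a), a path that $13\eta$-traces $w$ also $50\eta$-traces every path near $w$. For (b), precede $\lambda_1$ by the path from $a'$ to $a$.

For (c), choose paths $\lambda,\lambda',\lambda''$ that start at $a,b,a'$ and $13\eta$-trace $w_1\bar w_2w_3$, $\bar w_2w_3$, $w_3$, respectively. Also choose paths $\nu,\nu'$ that start at $b,a'$ and $13\eta$-trace $\bar w_1$, $w_2$, respectively. Apply Lemma \ref{track} to $\lambda$ and $\bar\nu\lambda'$, and then to $\bar\nu'\lambda''$ and $\lambda'$. We obtain
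\begin{align*}
s(\lambda(1),\lambda'(1))&=s(a,\nu(1))=\sigma(a,b,w_1)=+,\\
s(\lambda''(1),\lambda'(1))&=s(\nu'(1),b)=\sigma(a',b,w_2)=-.
\end{align*}
Also $s(\lambda''(1),b')=\sigma(a',b',w_3)=+$. Since $s$ is an order, $s(\lambda(1),b')=+$. This is (c).

\medskip
\textbf{Step 3: independence of the path.} Fix $a,b$ and write $\sigma(w)=\sigma(a,b,w)$. We claim that $\sigma(w')=\sigma(w)$ for any two moderate paths $w,w'$ from $g_1(a)$ to $g_2(b)$. Apply Step 1 to the loop $w'\bar w$. By the choice of $\ell$, all paths and homotopies below are admissible.

By (a), $\sigma(w')=\sigma(u_1\cdots u_kw)$. So it suffices to prove that $\sigma(u_iv)=\sigma(v)$, where $v=u_{i+1}\cdots u_kw$. Suppose instead that, say, $\sigma(v)=+$ and $\sigma(u_iv)=-$. If $j<m$ and $\sigma(\bar u_i^{\,j}v)=+$, then (c), with $w_1=v$, $w_2=u_iv$ and $w_3=\bar u_i^{\,j}v$, together with (a), gives $\sigma(\bar u_i^{\,j+1}v)=+$. By induction, $\sigma(\bar u_i^{\,m-1}v)=+$. But $\bar u_i^{\,m-1}v$ is homotopic to $u_iv$, contradicting (a).

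\medskip
\textbf{Step 4: the new order.} Apply Lemma \ref{core} to $g_1$ and $g_2$, obtaining maps $g_1',g_2'$ and core points $a_v,b_{v'}$. Suppose $d(qg_1'(y),qg_2'(y'))<\varepsilon$. Choose vertices $v,v'$ of simplices containing $y,y'$. Then $d(qg_1(a_v),qg_2(b_{v'}))<2\varepsilon$, so there is a short path $w$ from $g_1(a_v)$ to $g_2(b_{v'})$. Define
$$s'(y,y')=\sigma(a_v,b_{v'},w).$$
By Step 3, this does not depend on $w$. By (b) and Step 3, it does not change when $v$ or $v'$ is replaced by an adjacent allowed vertex. So it does not depend on the vertices either. Vertices of the smallest simplices containing $y$ and $y'$ remain allowed for all nearby points. Hence $s'$ is locally constant.

If $w_1,w_2,w_3$ in (c) are short, then $w_1\bar w_2w_3$ is moderate. Thus (c) and Step 3 show that $s'$ is an $\varepsilon$-order. Finally, $s'(y,y')=s(a_v,\lambda_2(1))$ and $d(g_1(a_v),g_1'(y))<2\eta$.
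\end{proof}

\section{The Counterexamples}

\begin{thm}\label{main}
For every $n\geq4$ there is a cell-like map $\pi:S^2\times S^{n-2}\to X$ onto a compact generalized $n$-manifold such that $X\times\R$ does not have the disjoint disks property.
\end{thm}

\begin{proof}
\textbf{The space $X$.} Let $M_0=S^2$ and $M_k=M$ for $k\geq1$. We define $\varepsilon_k$-good maps $p_k:M_k\to M_{k-1}$, and write $p_{j,k}=p_{j+1}\cdots p_k:M_k\to M_j$ for $j\leq k$. Let $\varepsilon_1=\frac1{100}$ and let $p_1$ be the projection. It is good because $S^{n-2}$ is simply connected.

Given $p_k$ and $\varepsilon_k$, take $\Omega$ from Theorem \ref{descent} with $q=p_k$. Choose $\eta$ small enough for that theorem, and so small that $\varepsilon_{k+1}=100\eta$ satisfies
\begin{equation}\label{small}
\diam p_{j,k}(A)<2^{-k}\varepsilon_k\quad\text{if }j\leq k,\ A\subset M_k,\ \diam A\leq30\varepsilon_{k+1}.
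\end{equation}
Let $p_{k+1}$ be given by Theorem \ref{tentacle} for $\Omega$, $\eta$ and $\delta=\varepsilon_{k+1}$, and let $H_{k+1}$ be the homotopy from the identity to $p_{k+1}$ provided there. The tracks of $p_kH_{k+1}$ have diameter at most $21\varepsilon_k$. By \eqref{small} at the preceding stage (or directly, if $k=1$),
\begin{equation}\label{tracks}
\text{the tracks of }p_{j,k}H_{k+1}\text{ have diameter less than }2^{-k}\text{ for }j<k.
\end{equation}
Let $X=\varprojlim(M_k,p_k)$. It is a compact metric space of dimension at most $n$.

\medskip
\textbf{The resolution.} By \eqref{tracks}, the maps $p_{j,k}:M\to M_j$ converge as $k\to\infty$ to a map $\pi_j$, and $d(\pi_j,p_{j,k})\leq2^{1-k}$ for $k>j$. The $\pi_j$ are the coordinates of a map $\pi:M\to X$. For $k\geq1$, the homotopies $p_{k,l}H_{l+1}$, $l\geq k$, concatenate to a homotopy $G_k$ from the identity of $M$ to $\pi_k$. Thus each $\pi_k$ is onto, and so is $\pi$. For $j<k$, the tracks of $p_{j,k}G_k$ have diameter at most $2^{1-k}$. Hence those of $\pi_jG_k$ have diameter at most $3\cdot2^{1-k}$.

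Let $x=(x_j)\in X$. Every neighborhood of $\pi^{-1}(x)$ contains a set of the form $\pi_j^{-1}B(x_j,r)$. For large $k$, the homotopy $G_k$ contracts $\pi^{-1}(x)$ to the point $x_k$ within that set. So $\pi$ is cell-like, and $X$ is a generalized $n$-manifold.

\medskip
\textbf{Failure of the DDP.} Let $h_0:S^2\to[-1,1]$ be the height function, and let $h_k$ and $h$ be its pullbacks to $M_k$ and $X$. Let $e:S^2\to X$ be the restriction of $\pi$ to $S^2\times\{\mathrm{pt}\}$. Its $M_1$-coordinate is essential. Suppose that $X\times\R$ has the DDP. Then the maps $(e,he)$ and $(e,0)$ have close approximations $(e_1,\tau_1)$ and $(e_2,\tau_2)$ with disjoint images. We may assume that the $M_1$-coordinates of $e_1,e_2$ are essential, and that $|\tau_1-he_1|<\frac14$ and $|\tau_2|<\frac14$. Their $M_k$-coordinates are then essential for every $k\geq1$.

Put $\theta_k=\frac12+2^{-k-1}$ and consider the following statement.
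\begin{quote}
$(\mathrm A_k)$ There are essential maps $f_1,f_2:S^2\to M_k$ and an $\varepsilon_k$-order $s$ on $(p_kf_1,p_kf_2)$ that equals $+$ at all pairs $(a,b)$ with $h_kf_1(a)\geq\theta_k$, and equals $-$ at all pairs with $h_kf_1(a)\leq-\theta_k$.
\end{quote}

The statement $(\mathrm A_k)$ holds for large $k$. Indeed, by compactness the two disjoint spheres have disjoint projections to some $M_j\times\R$. Let $f_i$ be the $M_k$-coordinate of $e_i$. For large $k$, \eqref{small} shows that $\tau_1(a)\neq\tau_2(b)$ whenever $d(p_kf_1(a),p_kf_2(b))<\varepsilon_k$. The sign of $\tau_1(a)-\tau_2(b)$ is the required order.

Next, $(\mathrm A_{k+1})$ implies $(\mathrm A_k)$. The maps $g_i=p_{k+1}f_i$ are essential and carry a $100\eta$-order, where $100\eta=\varepsilon_{k+1}$. By Theorem \ref{tentacle}(2), they satisfy the hypothesis of Theorem \ref{descent}. That theorem gives essential maps $g_i':S^2\to M_k$ and an $\varepsilon_k$-order on $(p_kg_1',p_kg_2')$. By \eqref{small}, the values of $h_k$ at $2\eta$-close points differ by less than $2^{-k}\varepsilon_k<\theta_k-\theta_{k+1}$. So the last assertion of Theorem \ref{descent} gives the required signs.

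Hence $(\mathrm A_1)$ holds. The maps $p_1f_i:S^2\to S^2$ in that statement have nonzero degree. Approximate them closely by smooth maps transverse to the meridian $w$ from the south pole to the north pole, with both poles as regular values. Since the degree is nonzero, the preimage of $w$ under each approximation contains an arc joining a preimage of the south pole to a preimage of the north pole. This arc $\frac{\varepsilon_1}2$-traces $w$ under $p_1f_i$. By Lemma \ref{track}, $s$ has the same value at the initial pair and at the terminal pair of these two arcs. But $\theta_1=\frac34$, so these values are $-$ and $+$. This contradiction completes the proof.
\end{proof}

\begin{cor}\label{any}
Every nonempty $n$-manifold $E$ without boundary, $n\geq4$, has a cell-like upper semicontinuous decomposition $G$ such that $E/G$ is a generalized $n$-manifold and $(E/G)\times\R$ is not a manifold. In particular, this holds for $E=\R^n$ and $E=S^n$.
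\end{cor}

\begin{proof}
By Theorem \ref{main}, some point $(x,u)\in X\times\R$ has no Euclidean neighborhood. Since $d(\pi_0,p_1)\leq1$, a small compact neighborhood $A$ of $x$ has $\pi^{-1}(A)\subset(S^2-\{\mathrm{pt}\})\times S^{n-2}$. The latter space embeds as an open subset of $\R^n$, and hence of $E$. Let $G$ consist of the images of the point inverses of $\pi$ over $A$, together with singletons. Then $G$ is cell-like and upper semicontinuous. The space $E/G$ is the union of a copy of $A$ and an open subset of $E$, so it is finite-dimensional and is a generalized $n$-manifold. It contains $\Int A$ as an open subset, so $(E/G)\times\R$ is not a manifold.
\end{proof}

\begin{cor}
For every $n\geq4$, the factor $\R^2$ in Daverman's product theorem cannot be replaced by $\R$, and there is a compact resolvable generalized $n$-manifold that satisfies none of the sufficient conditions listed in Section 2.
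\end{cor}

\begin{proof}
The space $X\times\R$ of Theorem \ref{main} has dimension at least $5$ and fails the DDP, so it is not a manifold.
\end{proof}

\section{Epilogue}

Theorem \ref{main} answers the last question of \cite{HR} over its whole range of dimensions. In particular, the ribbons theorems cannot be freed of general position hypotheses. The construction needs $n\geq4$ in an essential way: fundamental groups of open subsets of $\R^3$ are torsion-free, so the torsion used in Theorem \ref{descent} is not available there. We also have no control over the cellularity of the point inverses of $\pi$, or over the dimension of the image of the nondegenerate ones. The following forms of the problem, all found in \cite{HR,HRsurvey}, are therefore not decided here.

\begin{que}
Is $(\R^3/G)\times\R$ a manifold for every cell-like upper semicontinuous decomposition $G$ of $\R^3$?
\end{que}

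\begin{que}
Can the decomposition in Corollary \ref{any} be chosen cellular?
\end{que}

\begin{que}
Can it be chosen so that the image of its nondegenerate elements has dimension $n-2$?
\end{que}

\end{document}
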